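# Arnold diffusion for every small value of the perturbation parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be a convex integrable Hamiltonian with $d\ge3$ degrees of freedom. We prove that for a $C^r$-generic perturbation $P$, $2\le r\le\infty$, and for *every* sufficiently small $\varepsilon>0$, the system $h+\varepsilon P$ has orbits that are almost dense in a prescribed energy level. This proves Arnold's conjecture in the smooth convex case with its original quantifier on $\varepsilon$. Earlier theorems give only a residual set of values of $\varepsilon$.

## 1. Introduction

Consider
$$H(x,p)=h(p)+\varepsilon P(x,p),\qquad x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d,\quad d\ge 3 .$$
Arnold conjectured the following for the "general case" ([A]; we follow the wording in [CX]). Take any neighbourhoods of two tori $p=p'$ and $p=p''$ in one component of a level set of $h$. Then, for sufficiently small $\varepsilon$, some orbit meets both neighbourhoods.

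### Previous results

For convex $h$, the known theorems use Mather's *cusp-residual* genericity.

- For three, or two and a half, degrees of freedom, diffusion was announced by Mather and proved by Cheng [C] and Kaloshin–Zhang [KZ]; see also Marco [M]. In [KZ], $5\le r<\infty$ and the orbits are almost dense.
- Bernard–Kaloshin–Zhang [BKZ] obtained, in every dimension, a drift whose length depends on $P$ but not on $\varepsilon$.
- The strongest result in arbitrary dimension is due to Cheng–Xue [CX]. Let $7\le r\le\infty$ and fix finitely many balls centred on $h^{-1}(E)$. For $P$ in an open dense set, and for $\varepsilon$ in a *residual subset* of an interval $(0,\varepsilon_P)$, some orbit visits all the balls.

These results allow exceptional values of $\varepsilon$ accumulating at $0$, and give no bound on their measure.

### The new result

Let $h\in C^2(\mathbb R^d)$ be superlinear with positive definite Hessian, and let $E>\min h$. Let $\mathbb B$ be a closed ball containing $\{h\le E\}$ in its interior. Fix $2\le r\le\infty$. Let $\mathcal X$ be either $C^r(\mathbb T^d\times\mathbb B)$ or the space of potentials $C^r(\mathbb T^d)$.

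**Theorem 1.** *Let $d\ge3$. There are a meagre set $\mathcal Z\subset\mathcal X$ and, for each $\varrho>0$, an open dense set $\mathcal U_\varrho\subset\mathcal X$ with the following property. For each $P\in\mathcal U_\varrho\setminus\mathcal Z$ there is $\varepsilon_0>0$ such that, for **every** $\varepsilon\in(0,\varepsilon_0)$, the level $\{h+\varepsilon P=E\}$ contains a nonempty relatively open set of points whose orbits are $\varrho$-dense in that level.*

*The threshold $\varepsilon_0$ is locally uniform on $\mathcal U_\varrho$. The set $\mathcal Z$ is also shy: there is a random potential $V$, with compactly supported law in $C^\infty(\mathbb T^d)$, such that for every $P$ one has $P+V\notin\mathcal Z$ almost surely.*

**Corollary 2 (Arnold's conjecture, smooth convex case).** *For $P$ in a residual subset of $\mathcal X$ the following holds. If $h(p')=h(p'')\le E$, and $O',O''$ are neighbourhoods of $p',p''$, then for all sufficiently small $\varepsilon\neq0$ some orbit meets both $\mathbb T^d\times O'$ and $\mathbb T^d\times O''$.*

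To deduce the corollary, apply the theorem to $\pm P$, to rational energies, and to $\varrho=1/n$.

The main novelty is that no small value of $\varepsilon$ is excluded. The theorem also lowers the regularity to $C^2$ and gives almost dense orbits in every dimension. We do not treat analytic perturbations, and the threshold $\varepsilon_0$ depends on $P$.

### Method

The starting point is Bernard's forcing relation [B]. One transports pieces of pseudographs by the flow, changes their cohomology class near isolated heteroclinic orbits, and globalises by connectedness. Section 4 gives a version of this on an energy level.

The required nondegeneracy must hold for uncountably many cohomology classes at once. Since Cheng–Yan [CY], it has been obtained from the order structure of twist maps on normally hyperbolic cylinders. In Section 3 we prove it for all classes and all $\varepsilon$ simultaneously, with no such structure. The tool is a version of the isolation lemma of Mulmuley–Vazirani–Vazirani [MVV]. Sections 5 and 6 construct a connected set of classes to which the mechanism applies.

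## 2. Weak KAM preliminaries

Normalise $E=0$ and $h(0)<0$. Put $\Sigma=\{h=0\}$ and $\omega=\nabla h$, and let $\|P\|$ be the $C^2$ norm. Extend $P$ as $P(x,\pi(p))$, where $\pi:\mathbb R^d\to\mathbb B$ is smooth, equal to the identity near $\{h\le0\}$, and constant outside a compact set.

Call $\varepsilon\in(0,1]$ *admissible* if $\varepsilon\|P\|\le\eta_0$. We fix $\eta_0$ so small that these Hamiltonians are uniformly Tonelli, $H(x,0)\le h(0)/2$, and the level $\mathcal E=\{H=0\}$ is unaffected by the extension. Speeds on $\mathcal E$ are bounded by a constant $v_0\ge1$. The letters $C,\kappa$ denote positive constants.

Following Fathi's use of coverings (see [B, §7]), we work on $M=\mathbb R^d/2\mathbb Z^d$. Let $L$ be the Lagrangian and put $A_c(\gamma)=\int (L(\gamma,\dot\gamma)-c\cdot\dot\gamma)\,dt$. We use the following standard facts [F, CI, B].

**(W1)** A *$c$-subsolution* is a Lipschitz function $u:M\to\mathbb R$ with $H(x,c+\nabla u)\le0$ a.e. Equivalently, every curve $\gamma:[a,b]\to M$ has nonnegative *defect*
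$$A_c(\gamma)-u(\gamma(b))+u(\gamma(a)).$$
Subsolutions are equi-Lipschitz. They exist exactly for $c$ in the compact convex set $K=\{\alpha\le0\}$, where $\alpha$ is Mather's function, and they can then be chosen $\mathbb Z^d$-periodic. We have $\partial K=\{\alpha=0\}$.

A curve of zero defect is *calibrated*. It is the projection of an orbit in $\mathcal E$. It is *complete* if it is defined on $\mathbb R$. Let $I(u)$ be the union of the complete calibrated curves.

**(W2)** If a calibrated curve ends at $y$ with momentum $p$, then
$$u(y')\le u(y)+(p-c)\cdot(y'-y)+O(|y'-y|^2).$$
If it starts at $y$, the reverse inequality holds. The constants are uniform for durations at least $1$. In particular, $u$ is differentiable at interior points of calibrated curves, and its derivative there determines the curve. The velocity is a Lipschitz function on the compact set $I(u)$.

From now on let $c\in\partial K$.

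**(W3)** A subsolution is a *backward solution* if every point ends a calibrated curve defined on $(-\infty,0]$. It is a *forward solution* if every point starts a calibrated curve defined on $[0,\infty)$, called a *ray*. If $c_n\to c$, then normalised solutions of class $c_n$, and their calibrated curves, converge along subsequences to the corresponding objects of class $c$.

**(W4)** The Peierls barrier $B(y,x)$ is the liminf, as $T\to\infty$, of the least $A_c$-action from $y$ to $x$ in time $T$. It is Lipschitz and satisfies the triangle inequality. The function $B(y,\cdot)$ is a backward solution and $-B(\cdot,x)$ is a forward solution.

The Aubry set $\mathcal A=\{x:B(x,x)=0\}$ is nonempty and $\mathbb Z^d$-invariant. We have $B(x,y)+B(y,x)\ge0$, and equality partitions $\mathcal A$ into compact *static classes*. Moreover:

- If $x$ or $y$ lies in $\mathcal A$, then $B(y,x)$ is the infimum of $A_c$ over all curves from $y$ to $x$.
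- The difference of two subsolutions is constant on each static class.
- A backward solution satisfies $u=\min_{a\in\mathcal A}(u(a)+B(a,\cdot))$.
- The limit set of a ray $\gamma$ of a forward solution $v$ lies in one static class. For $a$ in that class, $v(\gamma(t))=v(a)-B(\gamma(t),a)$ for all $t\ge0$.

**(W5)** Through each point of $\mathcal A$ passes a complete curve that stays in its static class and is calibrated by every subsolution. There is a $C^1$ subsolution $g$ with $H(x,c+\nabla g)<0$ outside $\mathcal A$ [FS].

For $y,x\in\mathbb R^d$, let $D(y,x)$ be the infimum of $A_0$ over curves from $y$ to $x$ of any duration. Since $L\ge-h(0)/2>0$, the function $D$ is Lipschitz, and for $y\ne x$ it is attained by an orbit in $\mathcal E$. Curves with bounded $A_c$-action and large duration have large displacement. Hence, for a fixed lift $\tilde x$,
$$B(y,x)=\liminf_{|\tilde y|\to\infty}\big(D(\tilde y,\tilde x)-c\cdot(\tilde x-\tilde y)\big),\tag{1}$$
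where $\tilde y$ runs over the lifts of $y$.

## 3. Nondegeneracy for all classes and all $\varepsilon$

Call $H$ *regular* if the following hold for every $c\in\partial K$.

- **(R1)** There are finitely many static classes.
- **(R2)** Let $u$ be a $c$-subsolution. Let $\Delta$ be a small closed disc in a hyperplane, disjoint from $\mathcal A$ and transverse to the velocity at all points of $I(u)\cap\Delta$. Then $I(u)\cap\Delta$ is totally disconnected.

Generic finiteness of static classes goes back to Bernard–Contreras [BC]. The essential new point is (R2).

**Proposition 3.** *There is a meagre and shy set $\mathcal Z\subset\mathcal X$ such that $h+\varepsilon P$ is regular for every $P\notin\mathcal Z$ and every admissible $\varepsilon$.*

In this section, distances between curves are measured after projection to $\mathbb T^d$. Let $\mathcal Z_n$ be the set of $P$ with $\|P\|\le n$ for which there are an admissible $\varepsilon\ge1/n$, a class $c\in K$ and a $c$-subsolution $u$ satisfying one of the following.

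- **(Z1)** There are $d+2$ complete $u$-calibrated curves whose images are at mutual distance at least $1/n$.
- **(Z2)** For every $q\ge n$ there are complete $u$-calibrated curves $\gamma_1,\dots,\gamma_q$ with $\operatorname{dist}(\gamma_i(0),\gamma_j(\mathbb R))\ge q^{-3}$ for $i\ne j$.

These sets increase with $n$. They are closed, by compactness of the parameters, the normalised subsolutions and the calibrated curves. Put $\mathcal Z=\bigcup_n\mathcal Z_n$.

**Lemma 4.** *If $P\notin\mathcal Z$ and $\varepsilon$ is admissible, then $H$ is regular.*

*Proof.* Infinitely many static classes would give infinitely many disjoint compact projections in $\mathbb T^d$. By (W5), (Z1) would hold for large $n$.

Suppose (R2) fails. Then $I(u)\cap\Delta$ contains arbitrarily small nontrivial continua. Flow one of them for a short time. By (W2) and transversality, we get a set $X\subset I(u)$ bi-Lipschitz to the product of this continuum and an interval. We may assume that $X$ projects isometrically to $\mathbb T^d$ and has distance $2\eta>0$ from $\mathcal A$. For small $\rho$, it contains a $\rho$-separated set $X_\rho$ with at least $\kappa\rho^{-2}$ points.

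Take $g$ as in (W5). The $g$-defect of a $u$-calibrated curve is at most the oscillation of $u-g$. This defect accumulates at a positive rate at distance at least $\eta$ from $\mathcal A$. So every such curve spends a uniformly bounded time there. It therefore passes within $\rho$ of at most $C/\rho$ points of $X_\rho$.

Choose $q$ points of $X_\rho$ independently and uniformly. The probability that one of them lies within $\rho$ of the complete calibrated curve through another is at most $Cq^2\rho$. For $\rho=q^{-3}$ and large $q$, this is less than $1$. Thus (Z2) holds for large $n$. ∎

**Lemma 5 (isolation).** *Let $Z$ be finite and let $\xi$ be uniform in $[0,1]^Z$. For $\gamma$ in an arbitrary set $\mathcal C$, let*
$$J_\xi(\gamma)=J_0(\gamma)-\sum_{z\in Z}\xi_zw_z(\gamma).$$
*Fix $\lambda\in\mathbb R$, $\eta,w>0$ and $q\ge1$. Consider the event that $\inf J_\xi\ge\lambda-\eta$ and that there are $\gamma_1,\dots,\gamma_q\in\mathcal C$ and $z_1,\dots,z_q\in Z$ with*
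$$J_\xi(\gamma_i)<\lambda+\eta,\qquad w_{z_i}(\gamma_i)\ge w,\qquad w_{z_j}(\gamma_i)=0\quad(j\ne i).$$
*This event has probability at most $(2\eta|Z|/w)^q$.*

*Proof.* The event is Borel. Fix the $z_i$, which are necessarily distinct, and fix all other coordinates of $\xi$. Suppose $\xi$ and $\xi'$ both satisfy the conditions, and let the $\gamma_i$ be witnesses for $\xi$. Then
$$\lambda-\eta\le J_{\xi'}(\gamma_i)<\lambda+\eta-(\xi'_{z_i}-\xi_{z_i})w_{z_i}(\gamma_i).$$
Hence $\xi'_{z_i}-\xi_{z_i}\le2\eta/w$, and the same holds with $\xi,\xi'$ exchanged. The $q$ free coordinates thus lie in a cube of side $2\eta/w$. Sum over the choices of the $z_i$. ∎

**Lemma 6.** *Given $n,m\in\mathbb N$ and $\theta>0$, there is a random smooth potential $V$, linear in finitely many uniform variables, such that $\|V\|_{C^m}\le\theta$ and $\operatorname{Prob}(P+V\in\mathcal Z_n)\le\theta$ for every $P$.*

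*Proof.* Fix a smooth function $0\le\varphi\le1$ that equals $1$ on the ball of radius $1/5$ and is supported in the ball of radius $1/4$. For $0<s<1$, take an $(s/10)$-dense set $Z_s\subset\mathbb T^d$ with at most $Cs^{-d}$ points. With independent uniform $\xi_z\in[0,1]$, put
$$V_s(x)=s^\mu\sum_{z\in Z_s}\xi_z\,\varphi\big((x-z)/s\big),\qquad \mu=m+d+1.$$
Then $\|V_s\|_{C^m}\le Cs$. Define
$$a=(2d+\mu)(d+2)+1,\qquad b=(a+d+1)(d+1)+2d+1.$$
Fix an integer $q\ge n$ with $q\ge2(d+1)+(b+1)4^d(d+1)^2$. Take it so large that $\rho=q^{-3}$ gives $\|V_\rho\|_{C^m}\le\theta/2$.

We take $V=V_s+V_\rho$ with independent summands, where $s<\min(\rho/2,1/n)$ will tend to $0$. Put $T=s^{-a}$. The constants below do not depend on $P$ or $s$.

Call $(\varepsilon,c,u)$ *data* if $\|P+V\|\le n$, $\varepsilon\ge1/n$ is admissible for $P+V$, and $u$ is a $c$-subsolution of $h+\varepsilon(P+V)$. We will round $(\varepsilon,c)$ to a point $(\varepsilon',c')$ of a deterministic grid with $\varepsilon'\in[1/n,1]$. Let $J$ be the action with the rounded parameters. Its integrand is
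$$\sup_p\big(p\cdot\dot\gamma-h(p)-\varepsilon'P(\gamma,p)\big)-c'\cdot\dot\gamma-\varepsilon'V(\gamma).$$
So $J$ is affine in the random variables. For curves of speed at most $v_0$,
$$|J-A_c|\le\big(n|\varepsilon-\varepsilon'|+v_0|c-c'|\big)\cdot\text{duration}.\tag{2}$$

**Step 1.** *Outside an event of probability $O(s)$, the following holds for all data: among any $d+2$ calibrated curves of duration at least $T$, two have images at distance less than $s$.*

Suppose $d+2$ such curves are $s$-separated, and truncate them to duration $T$. Each spends time at least $T/|Z_s|$ within $s/10$ of some $z_i\in Z_s$. The other curves miss the support of the bump centred at $z_i$.

Round $(\varepsilon,c)$ to a grid of mesh $1/T$, which has $O(T^{d+1})$ points. Let $\mathcal C$ consist of all curves of duration $T$ and speed at most $v_0$. By (W1) and (2), $J\ge-C$ on $\mathcal C$ and $J<C$ on our curves. Condition on $V_\rho$ and apply Lemma 5 with $w=s^\mu T/(n|Z_s|)$. The total probability is at most
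$$CT^{d+1}\big(s^{-2d-\mu}/T\big)^{d+2}=Cs.$$
This proves Step 1. Its conclusion excludes (Z1).

**Step 2.** Suppose the conclusion of Step 1 holds, and some data have curves $\gamma_1,\dots,\gamma_q$ as in (Z2). We turn many of them into almost minimising curves with common endpoints.

By the pigeonhole principle, two of the points $\gamma_i(1+jT)$, $0\le j\le Cs^{-d}$, are within $s$ of each other in $M$. Call the arc between them the *future piece* of $\gamma_i$. It is calibrated and nearly closed, so its action is $O(s)$. Each of its $\mathbb Z^d$-translates has the same action and is nearly closed, so has $u$-defect $O(s)$. The same bound holds for all subarcs of these translates. Define *past pieces* similarly, at times $\le-1$.

Choose a maximal $s$-separated family of future pieces, and one of past pieces. Call their members *hubs*. By Step 1 there are at most $d+1$ hubs of each kind. Discard the indices $i$ that supply a hub.

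For each remaining $i$, the future piece comes within $s$, in $M$, of a translate of a future hub. The same holds in the past. There are at most $4^d(d+1)^2$ pairs of translated hubs. So at least $b+1$ indices use the same pair.

For these indices define $\tilde\gamma_i$ as follows. Follow the past hub from its beginning, jump to $\gamma_i$, follow $\gamma_i$, jump to the future hub, and follow that hub to its end. The jumps are unit-speed segments of length at most $s$. With two more such jumps, place the common endpoints in a fixed $s$-net of $M$. Then:

- $\tilde\gamma_i$ has defect $O(s)$ and duration at most $T'=Cs^{-a-d}$;
- $\tilde\gamma_i$ contains $\gamma_i|_{[-1,1]}$;
- $\tilde\gamma_i$ stays at distance more than $\rho/2$ from $\gamma_j(0)$ for the other selected indices $j$.

Choose $z_i\in Z_\rho$ within $\rho/10$ of $\gamma_i(0)$. The curve $\tilde\gamma_i$ spends time at least $\rho/(10v_0)$ where the bump at $z_i$ equals $1$. The other selected curves miss that bump.

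Round $(\varepsilon,c)$ to mesh $s/T'$. Round the increment of $u$ between the endpoints to a multiple $\lambda$ of $s$. Counting the endpoints too, there are $O(s^{-b})$ choices. For each choice, let $\mathcal C$ consist of the curves with these endpoints, speed at most $v_0$ and duration at most $T'$. By (W1) and (2),
$$\inf_{\mathcal C}J\ge\lambda-Cs,\qquad J(\tilde\gamma_i)<\lambda+Cs.$$
Condition on $V_s$ and apply Lemma 5 to $V_\rho$. The total probability is at most $Cs^{-b}(C_\rho s)^{b+1}$, which is $O(s)$ because $\rho$ is fixed. Taking $s$ small proves the lemma. ∎

*Proof of Proposition 3.* By Lemma 6, each closed set $\mathcal Z_n$ has empty interior. Take independent potentials $V^{(j)}$ from Lemma 6 with $(n,m,\theta)=(j,j,2^{-j})$. Their sum $V$ has a compactly supported law in $C^\infty$. Conditioning on all summands except the $j$-th gives $\operatorname{Prob}(P+V\in\mathcal Z_n)\le2^{-j}$ for every $j\ge n$. So this probability is zero. Lemma 4 completes the proof. ∎

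## 4. Forcing on an energy level

Fix a regular $H$ and a relatively open, flow-invariant set $R\subset\mathcal E$. We say that a calibrated curve *lies in $R$* if its orbit does.

**Definition.** A class $c\in\partial K$ is *reached by $R$* if there are a nonempty finite set $S\subset M$ and a function $f:S\to\mathbb R$ with this property: for every forward solution $v$ of class $c$, every $v$-ray starting at a minimum point of $(f-v)|_S$ lies in $R$.

By (W3), and since $\mathcal E\setminus R$ is closed, the same pair $(S,f)$ works for nearby classes. So the reached classes form an open subset of $\partial K$.

**Proposition 7.** *Let $\Gamma\subset\partial K$ be connected, and suppose every $c\in\Gamma$ has at least two static classes. If $R$ reaches one class of $\Gamma$, it reaches all of them.*

Say that a backward solution $u$ of class $c$ is *fed* on a compact set $X\subset\mathbb R^d$ if $c\cdot x+u$ is a locally uniform limit on $\mathbb R^d$ of Lipschitz functions $w_n$ such that:

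- $H(x,\nabla w_n)\le0$ a.e.;
- every point of $X$ ends a $w_n$-calibrated curve of duration $1$ lying in $R$.

The $w_n$ need not be periodic, and calibration for them refers to $A_0$.

**Lemma 8.** *Let $S\subset M$ be finite, $f:S\to\mathbb R$, and $u=\min_{y\in S}(f(y)+B(y,\cdot))$. Suppose that for each $x\in X$, all rays of $-B(\cdot,x)$ starting at minimum points of $f+B(\cdot,x)$ on $S$ lie in $R$. Then $u$ is fed on $X$.*

*Proof.* Put
$$w_n(x)=\min_y\big(f(y)+c\cdot y+D(y,x)\big),$$
where $y$ runs over the lifts of points of $S$ with $n\le|y|\le n'$. By (1) and equi-Lipschitz continuity, $w_n\to c\cdot x+u$ locally uniformly if $n'=n'(n)$ grows fast enough. The minimising orbits in this formula are $w_n$-calibrated, and for $x\in X$ their durations tend to infinity.

Suppose that for infinitely many $n$ such an orbit, ending at some $x_n\in X$, is outside $R$. Along a subsequence, $x_n\to x$, the orbits start above the same $y\in S$, and their projections to $M$ converge to a curve $\gamma:[0,\infty)\to M$ outside $R$. For each $t$, formula (1) gives
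$$u(x)\ge f(y)+A_c(\gamma|_{[0,t]})+B(\gamma(t),x)\ge f(y)+B(y,x)\ge u(x).$$
So $y$ is a minimum point and $\gamma$ is a ray of $-B(\cdot,x)$. This is a contradiction. ∎

*Proof of Proposition 7.* It suffices to show that a limit $c\in\Gamma$ of reached classes is reached. By Lemma 8, (W3) and a diagonal argument, some backward solution $u_*$ of class $c$ is fed on every compact set.

Let $\mathcal A_1,\dots,\mathcal A_N$ be the static classes, with $N\ge2$. Pick $a_i\in\mathcal A_i$ and put
$$u_i=B(a_i,\cdot),\qquad v_i=-B(\cdot,a_i),\qquad b_{ij}=B(a_i,a_j).$$
The sum of the $b_{ij}$ around any nonconstant cycle of indices is positive.

Call $i$ *initial* for a backward solution $u$ if $u(a_i)<u(a_j)+b_{ji}$ for all $j\ne i$. Positivity of cycles shows that an initial index exists. By (W4), $u-u_i$ is then constant near $\mathcal A_i$.

We use three further notions.

- The index $i$ is *lit* if there are an open neighbourhood $O$ of $\mathcal A_i$ and a backward solution $u$ such that $u-u_i$ is constant on $O$ and $u$ is fed on all compact subsets of the lift of $O$.
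- The index $j$ is *hit* if some $v_j$-ray with limit set in $\mathcal A_j$ lies in $R$.
- We write $i\to j$ if $i\ne j$ and $b_{ij}<b_{il}+b_{lj}$ for all $l\notin\{i,j\}$.

An initial index of $u_*$ is lit. The directed graph is strongly connected (compare [CP]). Indeed, take a longest chain of distinct indices from $i$ to $j$ with total cost $b_{ij}$. By positivity of cycles, all its steps are arrows.

**Claim 1.** *If $i$ is lit and $i\to j$, then $j$ is hit.*

Let $O,u$ witness that $i$ is lit. Let $Z$ be the set where $u_i-v_j$ takes its minimum value $b_{ij}$. This function is nonincreasing along $v_j$-rays, so the $v_j$-rays from $Z$ are $u_i$-calibrated. Hence $Z\subset I(u_i)$.

Take a compact neighbourhood of $\mathcal A_i$ inside $O$ that misses the other classes. Almost minimising curves from $a_i$ to $a_j$ cross its boundary. By (W4), that boundary contains a point $y_0\in Z\setminus\mathcal A$.

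Take a small disc in $O\setminus\mathcal A$, centred at $y_0$ and transverse to the velocities of $I(u_i)$. By (R2), $Z$ meets it in a compact totally disconnected set. So $y_0$ has a compact neighbourhood $\Delta$ in the interior of this disc whose relative boundary misses $Z$.

Lift $\Delta$ to $\mathbb R^d$, and let $w_n$ feed $u$ on it. Let $y_n$ minimise $w_n-c\cdot x-v_j$ on $\Delta$. Along a subsequence $y_n\to y\in Z\cap\Delta$, so $y_n$ is a relative interior point for large $n$.

Let $p_n^-$ be the final momentum of a $w_n$-calibrated curve in $R$ ending at $y_n$. Let $p_n^+$ be the initial momentum of a $v_j$-ray from $y_n$. By (W2), $p_n^--p_n^+$ is normal to $\Delta$. Pass to limits $p^\pm$. The function $u-v_j$ has a local minimum at $y$ in all directions, so (W2) gives $p^-=p^+$.

The velocity $\partial_pH(y,p^+)$ is transverse to $\Delta$. Hence, near $(y,p^+)$, the function $H$ is strictly monotone in the normal component of the momentum. Since $H(y_n,p_n^\pm)=0$, we get $p_n^-=p_n^+$ for large $n$. The ray from $y_n$ therefore lies in $R$.

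We may assume its limit class $\mathcal A_l$ does not depend on $n$. By (W4), $B(y_n,a_j)=B(y_n,a_l)+b_{lj}$. In the limit,
$$b_{ij}=B(a_i,y)+B(y,a_l)+b_{lj}\ge b_{il}+b_{lj}.$$
So $l\in\{i,j\}$. If $l=i$, the equality gives $y\in\mathcal A$, which is false. Thus $l=j$.

**Claim 2.** *If $j$ is hit, then $j$ is lit.*

Take an interior point $y$ of the ray, close to $\mathcal A_j$. The index $j$ is initial for $B(a,\cdot)$ when $a\in\mathcal A_j$, hence also for $B(y,\cdot)$. For $x\in\mathcal A_j$, the function $-B(\cdot,x)$ equals $v_j$ up to a constant. By (W2), its only ray from $y$ is the tail of the given ray. By (W3), for $x$ near $\mathcal A_j$ all rays of $-B(\cdot,x)$ from $y$ lie in $R$. Lemma 8 with $S=\{y\}$ proves the claim.

**Conclusion.** Every index is therefore hit. Choose an interior point $y_j$ of the corresponding ray, within a small distance $\eta$ of $\mathcal A_j$. The subsolution $g=\frac1N\sum_iu_i$ satisfies
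$$g(a_l)-g(a_j)\le b_{jl}-\kappa\qquad(l\ne j),$$
because $u_l(a_l)-u_l(a_j)=-b_{lj}<b_{jl}$. Put $S=\{y_1,\dots,y_N\}$ and $f=g|_S$.

Let $v$ be a forward solution and let $y_j$ minimise $g-v$ on $S$. Consider a $v$-ray from $y_j$, with limit class $\mathcal A_l$. If $l\ne j$, then (W4) gives
$$(g-v)(y_l)-(g-v)(y_j)\le g(a_l)-g(y_j)-B(y_j,a_l)+C\eta\le-\kappa+2C\eta.$$
For small $\eta$, independent of $v$, this contradicts minimality. So $l=j$. By (W4) the ray is a $v_j$-ray, and by (W2) it is the tail of the chosen ray. It lies in $R$, so $c$ is reached. ∎

**Lemma 9.** *Let $c\in\partial K$. If $c\pm sk\in K$ for some $s>0$ and some primitive $k\in\mathbb Z^d$, then $c$ has at least two static classes.*

*Proof.* Take $\mathbb Z^d$-periodic subsolutions $u_\pm$ of classes $c\pm sk$, and put $\phi=sk\cdot x+(u_+-u_-)/2$. Let $\chi$ be smooth and $2s$-periodic with $|\chi'|\le1$. By convexity, $(u_++u_-)/2+\chi\circ\phi$ is a $c$-subsolution on $M$. Comparing with $\chi=0$ shows that $\chi\circ\phi$ is constant on static classes.

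Take $a\in\mathcal A$ and $m\in\mathbb Z^d$ with $k\cdot m=1$. Then $\phi(a+m)=\phi(a)+s$, so a suitable $\chi$ separates $a$ from $a+m\in\mathcal A$. ∎

## 5. Segments in $\partial K$ along resonances

In this section $P$ stays in a $C^2$-bounded set and $\varepsilon$ is small. Constant subsolutions and Jensen's inequality give
$$\{h\le-C\varepsilon\}\subset K\subset\{h\le C\varepsilon\}.\tag{3}$$
An integer vector $m$ *resonates* at $p\in\Sigma$ if $m\cdot\omega(p)=0$. The *rank* of $p$ is the rank of the lattice of such vectors. Let $\Sigma_k$ be the set where a primitive vector $k$ resonates. Write $Q_p$ for the Hessian form of $h$ at $p$, and $Q_p(y)=Q_p(y,y)$.

### 5.1. The segments

By (3), there is a constant $a_1$ such that $p-\varepsilon a_1\omega(p)\in\operatorname{int}K$ for all $p\in\Sigma$. For $p\in\Sigma_k$, let $a_k(p)$ be the least $a$ for which the line $p-\varepsilon a\,\omega(p)+\mathbb Rk$ meets $K$. Let $I_k(p)\subset\partial K$ be the intersection of that line with $K$. By (3) and strong convexity, $-C\le a_k(p)<a_1$, and $I_k(p)$ lies within $C\sqrt\varepsilon$ of $p$.

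The function $a_k$ is lower semicontinuous by compactness. It is upper semicontinuous because the lines with $a_k(p)<a\le a_1$ meet $\operatorname{int}K$. Consequently, if $p_n\to p$, all limits of points of $I_k(p_n)$ lie in $I_k(p)$.

**Lemma 10.** *Let $Y\subset\Sigma_k$ be connected. If the lengths of the segments $I_k(p)$, $p\in Y$, have a positive lower bound, then the union of their relative interiors is connected.*

*Proof.* A partition of the union into two relatively closed sets induces a partition of $Y$. If $p_n\to p$ in $Y$, the midpoints of $I_k(p_n)$ accumulate in the relative interior of $I_k(p)$. So both parts of $Y$ are closed, and one is empty. ∎

### 5.2. Averaging

Let $P_j\to P$ in $C^2$ and $\varepsilon_j=\delta_j^2\to0$. Let $H_j$ and $K_j$ be the corresponding Hamiltonians and convex sets. Suppose $c_j\in\partial K_j$ converges to a point $p_*$ of rank at most $2$, and $k\cdot\omega(c_j)=O(\delta_j)$ for a primitive $k$.

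Pass to a subsequence such that $m\cdot\omega(c_j)/\delta_j$ converges in $[-\infty,\infty]$ for every $m\in\mathbb Z^d$. The vectors with finite limit form a lattice $\Lambda\ni k$. They resonate at $p_*$, so their real span $\Lambda_{\mathbb R}$ has dimension $1$ or $2$. Also $\Lambda=\Lambda_{\mathbb R}\cap\mathbb Z^d$. Let $F\subset\mathbb T^d$ be the subtorus tangent to $\Lambda_{\mathbb R}^\perp$.

Let $q_j$ minimise $h$ on $c_j+\Lambda_{\mathbb R}$, and put $\omega_j=\omega(q_j)\in\Lambda_{\mathbb R}^\perp$. Write
$$c_j=q_j+\delta_jb_j,\qquad h(q_j)=-\varepsilon_je_j.$$
By strong convexity and (3), the sequences $b_j\in\Lambda_{\mathbb R}$ and $e_j$ are bounded. We may assume $b_j\to b$ and $e_j\to e$. Moreover,
$$|m\cdot\omega_j|/\delta_j\to\infty\qquad(m\in\mathbb Z^d\setminus\Lambda).\tag{4}$$
Let $U$ be the average of $P(\cdot,p_*)$ over translations by $F$; it retains exactly the Fourier modes in $\Lambda$. Let $\bar\alpha$ be Mather's function of
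$$\bar H(x,y)=\tfrac12Q_{p_*}(y)+U(x),\qquad x\in\mathbb T^d/F,\quad y\in\Lambda_{\mathbb R}.$$

**Lemma 11.** *Along a further subsequence:*

1. *$\bar\alpha(b)\le e$.*
2. *If $\bar\alpha(b+\sigma k)\le e$ and $0<t<1$, then $c_j+t\sigma\delta_jk\in K_j$ for large $j$.*

*Proof of 1.* Let $\delta_jz_j$ be a $\mathbb Z^d$-periodic $c_j$-subsolution with $z_j(0)=0$. Strong convexity at $q_j$ gives
$$\delta_j^{-1}\omega_j\cdot\nabla z_j+\kappa|\nabla z_j|^2\le C\quad\text{a.e.}\tag{5}$$
By Young's inequality and integration along segments,
$$z_j(x+s\omega_j/\delta_j+\xi)-z_j(x)\le Cs+C|\xi|^2/s\qquad(s>0,\ \xi\in\mathbb R^d).$$
Fix $\tau>0$. By (4) and Weyl's criterion, the arcs $\{s\omega_j/\delta_j:\tau\le s\le2\tau\}$ equidistribute in $F$. Hence, uniformly in $x,x'$,
$$|z_j(x')-z_j(x)|\le C\tau+C\big(\operatorname{dist}(x'-x,F)+o(1)\big)^2/\tau.$$
Since $\tau$ is arbitrary, a subsequence of $z_j$ converges uniformly to an $F$-invariant Lipschitz function $z$.

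Let $\bar z_j$ be the $F$-average of $z_j$. Averaging (5) over $F$ removes its first term, so the $F$-averages of $|\nabla z_j|^2$ are uniformly bounded. It follows that $\nabla\bar z_j$ is bounded, and that the $F$-average of $P_j(x,c_j+\delta_j\nabla z_j)$ is $U+o(1)$. Jensen's inequality and Taylor's formula now give
$$\bar H(x,b_j+\nabla\bar z_j)\le e_j+o(1).$$
By convexity, $\bar H(x,b+\nabla z)\le e$ a.e.

*Proof of 2.* Assume $\sigma\ne0$. Fix $t<t'<1$ and put $b'=b+t'\sigma k$, so that $\bar\alpha(b')\le e$. Let $\bar{\mathcal A}$ be the Aubry set of $(\bar H,b')$ if equality holds, and the empty set otherwise. By [FS], there is a $C^1$ function $g$ on $\mathbb T^d/F$ with $\bar H(x,b'+\nabla g)\le e$, strictly outside $\bar{\mathcal A}$. Lift everything to $\mathbb R^d$ and put
$$\phi=z-g-t'\sigma k\cdot x.$$
The set $\phi(\bar{\mathcal A})\subset\mathbb R$ is closed and $|t'\sigma|$-periodic.

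*This set has measure zero.* A suitable convex combination of $b\cdot x+z$ and a lifted subsolution of class $b+\sigma k$ has class $b'$. It calibrates the complete curves in $\bar{\mathcal A}$, so $b\cdot x+z$ does too. By (W2),
$$|\phi(x)-\phi(x')|\le C|x-x'|^2\qquad(x,x'\in\bar{\mathcal A},\ |x-x'|\le1).$$
We now use the borderline Sard argument (compare [Ba]). Regard $\phi$ as a function on $\Lambda_{\mathbb R}$, adding a dummy variable if this space is a line. The inequality shows that planar null subsets of $\bar{\mathcal A}$ have null images.

Let $x$ be a density point of $\bar{\mathcal A}$ and fix $n$. For small $\rho$, any point of $\bar{\mathcal A}$ within $\rho$ of $x$ is joined to $x$ by $n$ steps in $\bar{\mathcal A}$ of length at most $3\rho/n$. So the oscillation of $\phi|_{\bar{\mathcal A}}$ on this ball is at most $C\rho^2/n$, and is therefore $o(\rho^2)$. Vitali's covering theorem shows that the image of the density points is null as well.

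We can thus choose a smooth $\chi:\mathbb R\to\mathbb R$ whose derivative is $|t'\sigma|$-periodic, takes values in $[0,1]$, has mean $1-t/t'$, and equals $1$ on the $2\eta$-neighbourhood of $\phi(\bar{\mathcal A})$ for some $\eta>0$. On the closed periodic set
$$X=\{x:\operatorname{dist}(\phi(x),\phi(\bar{\mathcal A}))\ge\eta\}$$
we have $\bar H(x,b'+\nabla g)\le e-2\theta$ for some $\theta>0$.

Approximate $P(\cdot,p_*)-U$ within $\theta$ by a trigonometric polynomial $\Pi$ with no modes in $\Lambda$. Let $\psi_j$ solve $\omega_j\cdot\nabla\psi_j=-\Pi$, with the same modes as $\Pi$. By (4), $\delta_j\|\psi_j\|_{C^1}\to0$. Put
$$g_j=g+\delta_j\psi_j,\qquad y_j=c_j+\delta_j(t'\sigma k+\nabla g_j).$$
Taylor expansion at $q_j$ gives, uniformly in $x$,
$$\varepsilon_j^{-1}H_j(x,y_j)\le\bar H(x,b'+\nabla g)-e+\theta+o(1).$$
This is negative on $X$ for large $j$.

The functions $\phi_j=z_j-g_j-t'\sigma k\cdot x$ converge uniformly to $\phi$. Define
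$$w_j=c_j\cdot x+\delta_j\big(t'\sigma k\cdot x+g_j+\chi\circ\phi_j\big).$$
Almost everywhere,
$$\nabla w_j=\big(1-\chi'(\phi_j)\big)\,y_j+\chi'(\phi_j)\,(c_j+\delta_j\nabla z_j).$$
For large $j$, the first coefficient vanishes outside $X$. By convexity, $H_j(x,\nabla w_j)\le0$ a.e. Finally, the choice of the mean of $\chi'$ makes $w_j-(c_j+t\sigma\delta_jk)\cdot x$ periodic. ∎

### 5.3. Opening a segment in the averaged system

Fix a smooth nonzero function $G:\mathbb R/\mathbb Z\to[0,1]$ that vanishes on $[-1/3,1/3]$. The next lemma uses Mañé's device of adding a potential that vanishes on a minimising orbit. Write $Q=Q_{p_*}$.

**Lemma 12.** *Let $\beta>0$. Suppose that $U+\beta G(k\cdot x)$ is either constant or of the form $W(l\cdot x)$, where $W\in C^2(\mathbb R/\mathbb Z)$, the vector $l\in\Lambda$ is independent of $k$, and $|Q(k,l)|\le\frac12Q(l)$. Then on every line parallel to $k$, the function $\bar\alpha$ attains its minimum on a nondegenerate interval.*

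*Proof.* Let $\bar\alpha_0$ correspond to $\beta=0$. Let $b_0$ minimise it on the line, with value $e_0$, and let $u$ be a corresponding subsolution. Choose $\zeta$ with $\zeta'$ smooth, $1$-periodic, of mean $1$, and supported in $\{G>0\}$. For small $|s|$, the function
$$b_0\cdot x+u+s\zeta(k\cdot x)$$
is a subsolution of $\bar H\le e_0$. So $\bar\alpha(b_0+sk)\le e_0$ for small $|s|$.

It remains to show that $\bar\alpha\ge e_0$ on the whole line. If $\Lambda$ has rank one, then $e_0=\max U$ and this is clear. In rank two, the constant case reduces to the other case by choosing $l$ long.

Put $\lambda=Q(k,l)/Q(l)$ and $\tilde k=k-\lambda l$. For $\beta=0$, the system splits into a pendulum in $\vartheta=l\cdot x$ and free motion in $\tilde k\cdot x$:
$$\bar\alpha_0(y_1l+y_2\tilde k)=\alpha_W(y_1)+\tfrac12Q(\tilde k)y_2^2.$$
The pendulum function $\alpha_W$ is $C^1$, since the period tends to infinity at the critical energy. At $b_0$ there is a calibrated orbit along which $\vartheta$ is constant or rotates monotonically, with mean speed $\nu=\alpha_W'(y_1)$. In both cases $\vartheta(t)-\nu t$ has oscillation at most $1$.

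Minimality of $b_0$ on the line gives $\lambda\nu+Q(\tilde k)y_2=0$. So along this orbit
$$k\cdot x(t)=\lambda(\vartheta(t)-\nu t)+\text{const}.$$
This has oscillation at most $1/2$. After translating the free coordinate, we may assume it stays in $[-1/3,1/3]$, where $G=0$. The mean action of this curve for $\bar H$ and any class $b_0+sk$ is then $-e_0$. Hence $\bar\alpha(b_0+sk)\ge e_0$. ∎

## 6. A connected network, and the proof of Theorem 1

**Lemma 13.** *Let $\mathcal L$ be a finite nonempty set of pairwise nonparallel primitive vectors. Fix finitely many nonempty open subsets of $\Sigma$, called targets. There are primitive vectors $k_1,\dots,k_n$, parallel neither to each other nor to vectors of $\mathcal L$, and compact connected sets $Y_i\subset\Sigma_{k_i}$, such that:*

1. *Each $p\in Y_i$ has rank at most $2$. At most one $l\in\mathcal L\cup\{k_1,\dots,k_{i-1}\}$ resonates at $p$, and this $l$ satisfies $|Q_p(k_i,l)|\le\frac12Q_p(l)$.*
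2. *The union of the $Y_i$ is connected and meets every target.*

*Proof.* The Gauss map identifies $\Sigma$ with the set of rays in frequency space, and $\Sigma_k$ with the rays in $k^\perp$. The hyperplanes $l^\perp$, $l\in\mathcal L$, divide this space into open convex cones, called chambers. Shrink each target so that it lies in a chamber. Make a finite list of *stations*, each a target or a facet of a chamber, such that every target occurs and consecutive stations belong to a common chamber.

*Station vectors.* We choose in turn a point and a vector $k$ for each station. The point is taken off the hyperplanes of $\mathcal L$ and of all earlier station vectors, except for the hyperplane of its own facet.

For a target, take a point of rank one in it, and let $k$ generate its resonance lattice.

For a facet in $l^\perp$, take a point $p$ of rank two in it. Such points are dense in $l^\perp$ because $d\ge3$. Complete $l$ to a basis $(l,k)$ of the resonance lattice. Subtract a multiple of $l$ from $k$ so that $|Q_p(k,l)|\le\frac12Q_p(l)$.

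Around each station point fix a small open convex cone that still avoids the excluded hyperplanes.

*Connectors.* Take two consecutive stations and their common chamber. For each of the two, intersect its hyperplane $k^\perp$ with its cone and with that chamber. This gives two nonempty relatively open convex pieces of distinct hyperplanes. Choose a point in each piece, off the other hyperplane. Since $d\ge3$, some hyperplane through the origin contains both points. It cuts both pieces transversally, and this is an open condition.

We may therefore take its normal to be a primitive integer vector $k'$, called a connector. Choose the connectors in turn, after all station vectors. We require that $k'$ lies in no plane spanned by two previously chosen vectors, including those of $\mathcal L$. We also require $Q_p(k')\ge4Q_p(k)$ for all previously chosen $k$ and all $p\in\Sigma$. In the intersection of $k'^\perp$ with each of the two pieces, pick a point of rank exactly two.

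*Paths.* For a connector, join its two points inside its hyperplane and chamber. For a station, join the station point to each adjacent connector point through the corresponding convex piece.

These paths can avoid all points of rank at least three. Indeed, such points lie in countably many subspaces of codimension two in the hyperplane, and a path of two segments with a generic middle vertex misses them. The paths define the sets $Y_i$, and assertion 2 holds.

*Ordering.* Number the connectors first, in reverse order of choice. Then number the station vectors, in order of choice.

On a connector's path, the only earlier vectors that can resonate are longer connectors. On a station's path, they are connectors and, at the station point of a facet, the vector $l$ of that facet.

Any three of our vectors that include a connector are independent. So two earlier vectors cannot both resonate at a point of $Y_i$, which has rank at most two. The required inequality holds for a facet vector $l$ by construction, and for a longer connector by Cauchy–Schwarz. ∎

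Say that a property holds *robustly at $P$* if, for some $\varepsilon_0>0$, it holds for all perturbations in a $C^2$-neighbourhood of $P$ and all $\varepsilon\in(0,\varepsilon_0)$. This is an open condition on $P$.

**Proposition 14.** *Let $O_1,\dots,O_N\subset\mathbb R^d$ be open sets meeting $\Sigma$. For $P$ in an open dense subset of $\mathcal X$, the following holds robustly: there is a connected set $\Gamma\subset\partial K$ that meets every $O_i$, and each of whose points has at least two static classes.*

*Proof.* Only density needs proof. Start with a trigonometric polynomial $P^0$ in $x$, whose coefficients may depend on $p$ if $\mathcal X$ allows it. Such functions are dense in $\mathcal X$. Choose $\mathcal L$ so that all modes of $P^0$ lie in $\bigcup_{l\in\mathcal L}\mathbb Zl$. Apply Lemma 13 with targets $O_i\cap\Sigma$. In each nonempty intersection $Y_i\cap Y_{i'}$, $i'<i$, choose one point and call it a *junction*. Define
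$$P^i=P^{i-1}-\beta_iG(k_i\cdot x),\qquad\beta_i>0.$$
We claim that the following hold robustly at $P^i$, whatever the positive numbers $\beta_1,\dots,\beta_i$.

- **(a)** For some fixed $\kappa>0$, all segments $I_{k_i}(p)$ with $p\in Y_i$ have length at least $\kappa\sqrt\varepsilon$.
- **(b)** At each junction $p\in Y_i\cap Y_{i'}$ with $i'<i$, the relative interiors of $I_{k_i}(p)$ and $I_{k_{i'}}(p)$ intersect.

Write $k=k_i$.

*Proof of (a).* Otherwise there are $P_j\to P^i$, $\varepsilon_j\to0$ and $p_j\to p_*$ in $Y_i$ such that $I_k(p_j)$ has length $o(\delta_j)$. Pick $c_j\in I_k(p_j)$. Since $c_j-p_j=O(\delta_j)$, Section 5.2 applies.

By Lemma 13(1), the averaged potential $U$ has the form required in Lemma 12. That lemma and Lemma 11(1) give $\sigma\ne0$ with $\bar\alpha(b+\sigma k)\le e$. By Lemma 11(2), $I_k(p_j)$ has length at least $|\sigma|\delta_j/2$. This is a contradiction.

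*Proof of (b).* Put $l=k_{i'}$. Take any sequences $P_j\to P^i$ and $\varepsilon_j\to0$, and pick
$$c_j=p-\varepsilon_ja_k(p)\omega(p)+\delta_js_jk\in I_k(p).$$
Here $\Lambda$ is the resonance lattice of $p$, and $q_j=p+O(\varepsilon_j)$. Along a subsequence, $b=(\lim s_j)k$. Also
$$U=\text{const}-\beta_iG(k\cdot x)-\beta_{i'}G(l\cdot x).$$
We have $e\ge\bar\alpha(b)\ge\max U$. The functions $s\zeta(k\cdot x)$ from the proof of Lemma 12 show that $\bar\alpha(sk)=\max U$ for small $|s|$.

Apply Lemma 11(2) with $t$ close to $1$. It shows that, for large $j$ in the subsequence, $I_k(p)$ has points on both sides of $p-\varepsilon_ja_k(p)\omega(p)$. As the sequences were arbitrary, $p-\varepsilon a_k(p)\omega(p)$ is robustly in the relative interior of $I_k(p)$.

The same argument applies to $l$. The two resulting points lie in $\partial K$, on one half-line issuing from the interior point $p-\varepsilon a_1\omega(p)$. So they coincide, which proves (b).

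Now choose the $\beta_i$ successively, each so small that the finitely many robust properties already obtained remain robust at $P^i$. We can also make $P^n$ arbitrarily close to $P^0$ in $\mathcal X$.

Let $\Gamma$ be the union of the relative interiors of all segments $I_{k_i}(p)$, $p\in Y_i$. Robustly at $P^n$, it is connected by (a), (b) and Lemma 10. It meets every $O_i$, since $I_k(p)$ is within $C\sqrt\varepsilon$ of $p$. Lemma 9 gives two static classes at each of its points. ∎

*Proof of Theorem 1.* Let $\mathcal Z$ be given by Proposition 3, and fix $\varrho>0$. Choose nonresonant points $p_1,\dots,p_N$ that are $\varrho/4$-dense in $\Sigma$. The linear flow of each $\omega(p_i)$ is minimal. So there are balls $O_i$ centred at $p_i$ such that, when $\varepsilon\|P\|$ is small, any orbit meeting $\mathbb T^d\times O_i$ passes within $\varrho/2$ of every point of $\mathbb T^d\times\{p_i\}$. An orbit in $\mathcal E$ that meets all these sets is then $\varrho$-dense in $\mathcal E$.

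Let $\mathcal U_\varrho$ be given by Proposition 14 for the concentric balls of half the radius. Take $P\in\mathcal U_\varrho\setminus\mathcal Z$ and any sufficiently small $\varepsilon>0$. All the smallness conditions are locally uniform on $\mathcal U_\varrho$. The Hamiltonian $H$ is regular, and $\Gamma$ contains a class $c_i$ in each half-size ball.

Let $R_i$ be the union of the orbits in $\mathcal E$ that meet $\mathbb T^d\times O_i$. This set is open and invariant. Along any ray of class $c_i$, strong convexity and (3) give
$$L-c_i\cdot\dot x=(p-c_i)\cdot\partial_pH\ge\kappa|p-c_i|^2-H(x,c_i)\ge\kappa|p-c_i|^2-C\varepsilon.$$
The integral of the left side stays bounded. So $|p-c_i|\le C\sqrt\varepsilon$ at some time. For small $\varepsilon$, every ray of class $c_i$ therefore lies in $R_i$.

In particular $R_1$ reaches $c_1$. Suppose $R_1\cap\dots\cap R_i$ reaches $c_i$. By Proposition 7 it reaches $c_{i+1}$. All rays of class $c_{i+1}$ lie in $R_{i+1}$, so $R_1\cap\dots\cap R_{i+1}$ reaches $c_{i+1}$ too.

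By induction, the open set $R_1\cap\dots\cap R_N$ reaches a class, and so it is nonempty. All its orbits are $\varrho$-dense in $\mathcal E$. ∎
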